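\documentclass[a4paper,10pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\spin}{\mathsf S}
\newcommand{\bc}{\mathsf b}
\newcommand{\sM}{\mathsf M}
\newcommand{\sG}{\mathsf G}
\newcommand{\sB}{\mathsf B}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
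\newcommand{\eps}{\varepsilon}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\SL}{\mathrm{SL}_2(\CC)}
\newcommand{\CLE}{\mathrm{CLE}_4}
\newcommand{\SLE}{\mathrm{SLE}_4}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\itr}{int}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{All multi-point spin correlations of the critical $4$-Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the scaling limit of every multi-point spin correlation of the critical $4$-Potts model on the square lattice, in the full plane and in Jordan domains with free or monochromatic boundary conditions. Each limit is a finite sum of roots of explicit determinants of Vandermonde type. This extends a formula of Chen and Xia, which covers one of the three spin components in the full plane. We also recover the limits of the $q=4$ random-cluster connection probabilities from an isomonodromic tau function. The proof starts from the recent convergence of the loops to $\CLE$. Its main step extends Dub\'edat's identity between $\CLE$ observables and tau functions to $\SU$ monodromy with non-zero local exponents. The Potts spins correspond to monodromy in the quaternion group.
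\end{abstract}

\maketitle

\section{Background and motivation}

Conformal field theory predicts exact formulas for the multi-point correlation functions of critical planar lattice models. For the spins of the Ising model, such formulas were proved by Chelkak, Hongler and Izyurov~\cite{CHI}. The $4$-Potts model is the endpoint of the Ashkin--Teller critical line, and its spins are expected to be twist fields of a free boson~\cite{Zam}. A spin with four values has three independent centered components $\spin^1,\spin^2,\spin^3$. To describe the model, one needs their mixed correlations.

Rigorous results are recent. The convergence of the six-vertex height function to the Gaussian free field~\cite{DKLM} led to the critical exponents and the two-point function~\cite{q4}. Chen and Xia~\cite[Theorem~2.2]{CX} then proved that the full-plane correlations of a \emph{single} component, the two-state fuzzy Potts field, converge to
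\begin{equation}\label{e.CX}
\sum_{\xi\in\{\pm1\}^n,\ \sum_j\xi_j=0}\ \prod_{i<j}|z_i-z_j|^{\xi_i\xi_j/4}.
\end{equation}
Since then, Averous, Duminil-Copin, He, Lammers and Manolescu~\cite{ADHLM} have shown that the random-cluster loops converge to $\CLE$; see also~\cite{OAI}. They deduce that Potts correlations in simply connected domains have conformally covariant limits, but do not compute them. In the continuum, Aru and Lupu~\cite{AL} computed two-point functions of $\CLE$ gaskets in a domain. Ang, Cai, Sun and Wu~\cite{ACSW} computed three-point functions of CLE on the sphere, of the kind predicted in~\cite{DV}. We know of no rigorous formula for a mixed Potts correlation with four or more points.

In this paper we compute all of them, in the plane and in domains (Theorem~\ref{t.Potts}). As a consequence, the three magnetization fields converge jointly (Corollary~\ref{c.field}). We also obtain the individual connection probabilities of any number of points (Theorem~\ref{t.conn}).

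The three components cannot be treated as commuting charges of one height function. We therefore weight each loop by half the trace of its holonomy in a flat $\SU$ connection, an idea that Kenyon~\cite{Ken} introduced for double dimers. Dub\'edat~\cite{Dub} showed that the $\CLE$ expectation of such a product is a Jimbo--Miwa--Ueno tau function when the local monodromies are unipotent and close to the identity. In that case a loop around a single point has weight one, whereas a spin insertion requires weight zero. Theorem~\ref{t.CLE} treats all weights in between, and weight zero is reached as a limit.

Several ingredients are borrowed. The $\SLE$ martingale is Dub\'edat's. The sum over signs that selects primal clusters is a non-commutative form of the charge completion in~\cite{CX}. Recovering lamination probabilities from a tau function follows the program of~\cite{Ken,BC,BW}. In physics, four-point functions at central charge one were written in terms of tau functions by Gavrylenko and Santachiara~\cite{GS}.

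As in~\cite{CX}, correlations are normalized by the lattice two-point function. We do not determine its predicted logarithmic correction.

\section{Setting and main results}

Let $\phi_{\delta\Z^2}$ be the random-cluster measure on $\delta\Z^2\subset\CC$ with $q=4$ and $p=2/3$. For a bounded Jordan domain $D$, fix simple lattice circuits that converge uniformly to $\partial D$ as curves, and let $D_\delta$ be the graph on and inside the circuit. We write $\phi^\bc_{D_\delta}$ for the free ($\bc=0$) or wired ($\bc=1$) measure. In the wired case the circuit is open.

The critical $4$-Potts model is obtained by giving each cluster an independent uniform color $(\spin^1,\spin^2)\in\{\pm1\}^2$. The wired boundary cluster receives $(1,1)$. Put $\spin^3=\spin^1\spin^2$, so that $\spin^1,\spin^2,\spin^3$ span the centered functions of the color. The expectations are denoted by $\E_\delta$ and $\E^\bc_{D_\delta}$. With $z_\delta$ a lattice point closest to $z$, set
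\[
\varrho(\delta):=\tfrac12\,\phi_{\delta\Z^2}[0\leftrightarrow 1_\delta].
\]
It is known that $\varrho(\delta)=\delta^{1/4+o(1)}$~\cite{q4}.

\subsection{Spin correlations}
Consider distinct points $x_1,\dots,x_m\in\CC$ with labels $a_j\in\{1,2,3\}$, read modulo $3$. Let $m_b$ be the number of labels equal to $b$. The labels are \emph{balanced} if $m_1\equiv m_2\equiv m_3\pmod 2$. In that case the numbers $k_b:=(m-m_b)/2$ are integers with sum $m$. A \emph{root vector} is any of the $2^m$ solutions $s\in\CC^m$ of
\begin{equation}\label{e.s}
s_j^2=-\frac{P_{a_j+1}(x_j)}{P_{a_j-1}(x_j)},\qquad\text{where}\quad P_b(w):=\prod_{i:\,a_i=b}(w-x_i).
\end{equation}
Let $\sM_s$ be the $m\times m$ matrix, in the basis of monomials, of the linear map
\[
(p_1,p_2,p_3)\longmapsto\big(s_j\,p_{a_j+1}(x_j)-p_{a_j-1}(x_j)\big)_{1\le j\le m}
\]
on triples of polynomials with $\deg p_b<k_b$. Define
\begin{equation}\label{e.Q}
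Q(x,s):=2^{-m/2}\,|\det\sM_s|\prod_{i<j}|x_i-x_j|^{-\beta_{ij}},\qquad
\beta_{ij}:=\begin{cases}1/2,&a_i=a_j,\\ 1/4,&a_i\ne a_j.\end{cases}
\end{equation}

\begin{theorem}\label{t.Potts}
Let $n\ge1$ and $a\in\{1,2,3\}^n$. The following limits hold locally uniformly over distinct points $z=(z_1,\dots,z_n)$.

\emph{(i)} In the plane, the correlation vanishes unless $a$ is balanced, and then
\begin{equation}\label{e.plane}
\lim_{\delta\to0}\varrho(\delta)^{-\frac n2}\,\E_\delta\Big[\prod_{j=1}^n\spin^{a_j}_{(z_j)_\delta}\Big]=\sum_{s}Q(z,s)^{1/2},
\end{equation}
where $s$ runs over the root vectors of $z$.

\emph{(ii)} Let $\varphi$ map $D$ conformally onto the upper half-plane $\HH$. Give the $2n$ points $x=(\varphi(z),\overline{\varphi(z)})$ the labels $(a,a)$, and fix a root vector of the form $(s,\bar s)$. Then, for $\bc\in\{0,1\}$,
\begin{equation}\label{e.domain}
\lim_{\delta\to0}\varrho(\delta)^{-\frac n2}\,\E^\bc_{D_\delta}\Big[\prod_{j=1}^n\spin^{a_j}_{(z_j)_\delta}\Big]
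=\prod_{j=1}^n|\varphi'(z_j)|^{\frac18}\,\bigg|\sum_{\xi\in\{\pm1\}^n}(\xi_1\cdots\xi_n)^{1-\bc}\,Q\big(x,(\xi s,\xi\bar s)\big)^{1/4}\bigg|,
\end{equation}
where $\xi s=(\xi_js_j)_j$.
\end{theorem}

\begin{remark}
Write $\langle a_1\cdots a_n\rangle$ for the limit~\eqref{e.plane}, and $z_{ij}=z_i-z_j$. If all labels equal $1$, then $s_j=\pm i$. Passing to the polynomials $\pm ip_2-p_3$ splits $\sM_s$ into two Vandermonde blocks and gives~\eqref{e.CX}. The first mixed cases are
\begin{gather*}
\langle123\rangle=2^{7/4}|z_{12}z_{13}z_{23}|^{-1/8},\\
\langle1122\rangle=2^{3/2}\,\frac{|\sqrt{z_{13}z_{24}}+\sqrt{z_{14}z_{23}}|^{1/2}+|\sqrt{z_{13}z_{24}}-\sqrt{z_{14}z_{23}}|^{1/2}}{|z_{12}z_{34}|^{1/4}\,|z_{13}z_{14}z_{23}z_{24}|^{1/8}}.
\end{gather*}
The first gives the Delfino--Viti three-point constant $2^{1/4}$. The second gives all four-point connectivities in closed form. For instance, the normalized probability that four points lie in one cluster tends to
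\[
\tfrac12\big(\langle1122\rangle+\langle1212\rangle+\langle1221\rangle-\langle1111\rangle\big).
\]

Let $\CR$ denote the conformal radius and $G_D$ the Green function, with $G_\DD(w,0)=-\log|w|$. For $a=(1,2)$ and $\bc=1$, formula~\eqref{e.domain} reads $4\cosh(\frac12G_D(z_1,z_2))^{1/4}\prod_j\CR(z_j,D)^{-1/8}$. By Landen's transformation, this agrees with~\cite[Theorem~1.2]{AL}.
\end{remark}

Let $\Phi^b_\delta:=\delta^2\varrho(\delta)^{-1/2}\sum_{z\in\delta\Z^2}\spin^b_z\boldsymbol\delta_z$, where $\boldsymbol\delta_z$ is a Dirac mass.

\begin{corollary}\label{c.field}
For $\gamma>1$, the triple $(\Phi^1_\delta,\Phi^2_\delta,\Phi^3_\delta)$ converges in law in $H^{-\gamma}_{\rm loc}(\R^2)^3$. The limit is determined by its moments, which are the integrals of~\eqref{e.plane} against test functions.
\end{corollary}

\subsection{Loops and tau functions}
Let $D\ne\CC$ be simply connected, with distinct marked points $z_1,\dots,z_n$. The inclusion of $D\setminus z$ in $\CC\setminus z$ is a homotopy equivalence, and we identify their fundamental groups. Let $\chi$ be a representation of this group in $\SU$, and put $W_\chi(\ell):=\frac12\tr\chi(\ell)$. We always assume that a small loop around $z_j$ has eigenvalues $e^{\pm2\pi i\theta_j}$ with $\theta_j\in[0,\frac14]$.

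There is a multivalued holomorphic map $Y:D\setminus z\to\SL$, unique up to a constant left factor in $\SU$, such that:
\begin{itemize}
\item continuation along a loop $\ell$ turns $Y$ into $Y\chi(\ell)$;
\item near $z_j$, each branch equals $H_j(w)(w-z_j)^{\Theta_j}$, where $H_j$ is holomorphic and $\Theta_j$ is Hermitian with eigenvalues $\pm\theta_j$;
\item the operator norm $\|Y\|$ tends to $1$ at $\partial D$, that is, $Y$ is unitary on the boundary.
\end{itemize}
For $D=\HH$, extend $Y$ by $Y(\bar w)=(Y(w)^*)^{-1}$ and put $x=(z,\bar z)$. Then
\[
A(w):=Y'(w)Y(w)^{-1}=\sum_{k=1}^{2n}\frac{A_k}{w-x_k}\qquad\text{and}\qquad T(w):=\tfrac12\tr A(w)^2
\]
are rational. The \emph{tau function} $\tau_\HH(z,\chi)>0$ is defined, following~\cite{JMU}, by
\begin{equation}\label{e.JMU}
d\log\tau_\HH=\sum_{k=1}^{2n}\res_{x_k}T\;dx_k,
\end{equation}
where $\chi$ is carried along as the points move. We normalize it so that $\tau_\HH\prod_j(2\Im z_j)^{2\theta_j^2}\to1$ when all hyperbolic distances between the points tend to infinity. For a conformal map $\varphi:D\to\HH$, set
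\[
\tau_D(z,\chi):=\tau_\HH(\varphi(z),\varphi_*\chi)\prod_j|\varphi'(z_j)|^{2\theta_j^2}.
\]
Section~\ref{s.tau} shows that these objects are well defined, and that $\tau_D$ is continuous in $(z,\chi)$.

A \emph{lamination} is an isotopy class of finite families of disjoint simple loops in $\CC\setminus z$, each surrounding at least two marked points. Given a loop ensemble, let $\boldsymbol\Gamma$ be the lamination formed by its loops that surround at least two marked points. Let $\ell_j$ be the outermost loop that surrounds $z_j$ and no other marked point. Put $R_j:=\CR(z_j,\itr\ell_j)$, and $R_j:=0$ if there is no such loop.

\begin{theorem}\label{t.CLE}
If $\theta_j<\frac14$ for all $j$, then nested $\CLE$ in $D$ satisfies
\begin{equation}\label{e.C}
\E\bigg[\prod_{\ell\in\boldsymbol\Gamma}W_\chi(\ell)\prod_{j=1}^n\cos(2\pi\theta_j)\,R_j^{-2\theta_j^2}\bigg]=\tau_D(z,\chi).\tag{C}
\end{equation}
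\end{theorem}

\subsection{Connection probabilities}
Draw disjoint parallel rays from the marked points to infinity. Let $|\Gamma|$ be the minimal number of times a lamination $\Gamma$ crosses them. For $g\in\SU^n$, let $\chi_g$ be the representation that picks up $g_j^{\pm1}$ at each crossing of the $j$th ray, and set $W_\Gamma(g):=\prod_{\ell\in\Gamma}W_{\chi_g}(\ell)$. Let $\mathbb S$ be the two-sphere of traceless elements of $\SU$, with its uniform probability measure. For $u\in\mathbb S^n$, define
\[
\cT^\bc_D(u):=\sum_{\xi\in\{\pm1\}^n}(\xi_1\cdots\xi_n)^{1-\bc}\,\tau_D(z,\chi_{\xi u}).
\]
We will see that the polynomials $W_\Gamma$ are linearly independent in $L^2(\mathbb S^n)$. Let $(W^*_{\Gamma,k})_{|\Gamma|\le k}$ be the basis dual to $(W_\Gamma)_{|\Gamma|\le k}$ within their span.

The lattice loops are the boundary components of the $\delta/4$-neighborhoods, in the sup norm, of the open clusters. On the lattice the marked points are vertices. Let $E_\delta(\Gamma)$ be the event that $\boldsymbol\Gamma=\Gamma$ and that no loop surrounds exactly one marked point.

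\begin{theorem}\label{t.conn}
For a bounded Jordan domain $D$, the limit $p(\Gamma):=\lim_{\delta\to0}\varrho(\delta)^{-n/2}\phi^\bc_{D_\delta}[E_\delta(\Gamma)]$ exists in $\ell^1$, and
\begin{equation}\label{e.gen}
\sum_\Gamma p(\Gamma)W_\Gamma(u)=\cT^\bc_D(u),\qquad u\in\mathbb S^n.
\end{equation}
Conversely, with an error $O(e^{-ck^2})$ in $\ell^1$,
\begin{equation}\label{e.inv}
p(\Gamma)=\lim_{k\to\infty}\int_{\mathbb S^n}\cT^\bc_D(u)\,W^*_{\Gamma,k}(u)\,du.
\end{equation}
\end{theorem}

Two vertices are connected exactly when no loop separates them. Hence, for a partition $\mathsf P$ of the marked points without singletons, the event $E_\delta(\mathsf P)$ that the clusters induce $\mathsf P$ is a disjoint union of events $E_\delta(\Gamma)$. Theorem~\ref{t.conn} thus gives its limiting probability, as a convergent expansion rather than a closed formula. The full-plane value is the limit over large discs, by~\eqref{e.mix} below.

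\subsection{Inputs}
We use the FKG inequality, the Markov property, comparison of boundary conditions and the RSW estimates of~\cite{DST}. We also use their standard consequences, mixing and quasi-multiplicativity of the one-arm probability~\cite[Section~2]{DM}. The main input is the following. It is stated in~\cite{ADHLM} for free boundary conditions, and the wired case follows by self-duality.

\begin{theorem}[{\cite[Theorem~1.1]{ADHLM}}]\label{t.input}
Under $\phi^\bc_{D_\delta}$, the loops converge in law to nested $\CLE$ in $D$, macroscopic loops being matched in the uniform distance modulo reparametrization.
\end{theorem}

In particular, $(\boldsymbol\Gamma,R_1,\dots,R_n)$ converges in law.\footnote{Two loops around $z_j$ cannot have the same limit. Condition on the outer one and apply RSW in dyadic annuli around its point closest to $z_j$. With probability $1-O(\eta^c)$, the next loop is closer to $z_j$ by at least $\eta$.} Below, $B_r(z)$ is a Euclidean disc, $B_r=B_r(0)$, and $c,C$ are positive constants that do not depend on $\delta$.

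\section{Proof of Theorems~\ref{t.Potts} and~\ref{t.conn} modulo some results}

We let the marked vertices be any lattice points that converge to $z$, and still call them $z_j$. This gives the local uniformity in Theorem~\ref{t.Potts}.

In the unit disc with the single marked point $0$, set
\[
\alpha_\delta(r):=\phi^1_{\DD_\delta}[R_1\le r],\qquad \alpha(r):=\PP[R_1\le r],\qquad f(\delta):=\tfrac12\alpha_\delta(0),
\]
where $\PP$ is the law of $\CLE$. By~\cite{SSW}, $-\log R_1$ is distributed under $\PP$ as the exit time of a standard Brownian motion from $(-\pi,\pi)$. Therefore
\begin{equation}\label{e.SSW}
\alpha(r)\asymp r^{1/8}\quad(r\le1),\qquad \cos(2\pi\theta)\,\E\big[R_1^{-2\theta^2}\big]=1\quad(0\le\theta<\tfrac14).
\end{equation}
We first work with the normalization $f$.

\begin{proposition}\label{p.main}
Theorems~\ref{t.Potts} and~\ref{t.conn} hold with $f(\delta)$ in place of $\varrho(\delta)^{1/2}$.
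\end{proposition}

\begin{proof}[Proof of Theorems~\ref{t.Potts} and~\ref{t.conn}]
For $a=(1,1)$ and $z=(0,1)$, the right side of~\eqref{e.plane} equals $2$. The proposition then gives $\varrho(\delta)/f(\delta)^2\to1$.
\end{proof}

Besides~\eqref{e.C}, the proposition rests on four statements, all proved in Section~\ref{s.rest}. For $r\in[0,\infty)^n$, define
\[
\mu_{\delta,r}(\Gamma):=\frac{\phi^\bc_{D_\delta}[\boldsymbol\Gamma=\Gamma,\ R_j\le r_j\text{ for all }j]}{\alpha_\delta(r_1)\cdots\alpha_\delta(r_n)},
\]
and define $\mu_r$ in the same way for $\CLE$ when all $r_j>0$. First, uniformly in $r$, in $k\ge0$ and in small $\delta$,
\begin{equation}\label{e.A}
\sum_{|\Gamma|\ge k}\mu_{\delta,r}(\Gamma)\le Ce^{-ck^2}.\tag{A}
\end{equation}
Call $\Gamma$ \emph{admissible} if every $z_j$ is surrounded by an even number of its loops when $\bc=1$, and by an odd number when $\bc=0$. Each loop separates a primal cluster from a dual one, so $E_\delta(\Gamma)$ is empty for other $\Gamma$. Second, for admissible $\Gamma$ and $r\in(0,1)^n$,
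\begin{equation}\label{e.B}
\limsup_{\delta\to0}|\mu_{\delta,0}(\Gamma)-\mu_{\delta,r}(\Gamma)|\le C(\max_jr_j)^c.\tag{B}
\end{equation}
Let $\be_1,\be_2,\be_3\in\mathbb S$ be the quaternion units and $\be_a:=(\be_{a_j})_j$. Third, in the setting of Theorem~\ref{t.Potts}(ii), there is a root vector $(s,\bar s)$ such that, for all $\xi\in\{\pm1\}^n$,
\begin{equation}\label{e.D}
\tau_D(z,\chi_{\xi\be_a})=Q\big(x,(\xi s,\xi\bar s)\big)^{1/4}\prod_j|\varphi'(z_j)|^{1/8}.\tag{D}
\end{equation}
Fourth, for all $k\ge1$ and all real coefficients $c_\Gamma$,
\begin{equation}\label{e.E}
\sum_{|\Gamma|\le k}|c_\Gamma|\le(Ck)^k\,\Big\|\sum_{|\Gamma|\le k}c_\Gamma W_\Gamma\Big\|_{L^2(\mathbb S^n)}.\tag{E}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p.main} modulo \eqref{e.A}--\eqref{e.E} and Lemma~\ref{l.cluster}]
\emph{Step 1: laminations.} By Theorem~\ref{t.input}, $\mu_{\delta,r}\to\mu_r$ for almost every $r$, and we only use such $r$. By~\eqref{e.B}, for admissible $\Gamma$ the limits $\lim_{\delta\to0}\mu_{\delta,0}(\Gamma)$ and $\lim_{r\to0}\mu_r(\Gamma)$ exist and agree. Their value is $2^{-n}p(\Gamma)$ by the definition of $f$. By~\eqref{e.A}, both limits hold in $\ell^1$.

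For $0<\theta<\frac14$, consider the measure
\[
\nu_\theta(dr):=2\theta^2\cos(2\pi\theta)\,r^{-2\theta^2-1}\alpha(r)\,dr\qquad\text{on }(0,\infty).
\]
It has mass one by~\eqref{e.SSW}, and it concentrates at $0$ as $\theta\uparrow\frac14$. Apply~\eqref{e.C} to $g_j=\exp(2\pi\theta u_j)$ and write $R^{-2\theta^2}=\int_R^\infty2\theta^2r^{-2\theta^2-1}dr$. This gives
\[
\tau_D(z,\chi_g)=\sum_\Gamma W_\Gamma(g)\int\mu_r(\Gamma)\,\nu_\theta^{\otimes n}(dr).
\]
As $\theta\uparrow\frac14$ we have $g\to u$. By~\eqref{e.A} and the continuity of $\tau_D$,
\[
\tau_D(z,\chi_u)=\lim_{\theta\uparrow1/4}\sum_\Gamma W_\Gamma(u)\int\mu_r(\Gamma)\,\nu_\theta^{\otimes n}(dr).
\]
Replacing $u_j$ by $-u_j$ changes the sign of the weight of each loop around $z_j$. Hence $\sum_\xi(\xi_1\cdots\xi_n)^{1-\bc}W_\Gamma(\xi u)$ equals $2^nW_\Gamma(u)$ if $\Gamma$ is admissible, and $0$ otherwise. Summing the last display over $\xi$ proves~\eqref{e.gen}.

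The integrals in~\eqref{e.inv} are the coefficients of the orthogonal projection of $\cT^\bc_D$ onto the span of $(W_\Gamma)_{|\Gamma|\le k}$. Since $|W_\Gamma|\le1$, this projection is within $\sum_{|\Gamma|>k}p(\Gamma)\le Ce^{-ck^2}$ of $\sum_{|\Gamma|\le k}p(\Gamma)W_\Gamma$ in $L^2$. Now~\eqref{e.E} gives~\eqref{e.inv}.

\emph{Step 2: spins in a domain.} Averaging over colors shows that the spin correlation is the probability of the following event $F$: every cluster, apart from the wired one, carries balanced labels. Equivalently, every loop encloses balanced labels.

Take $\chi=\chi_{\be_a}$. A loop that encloses unbalanced labels has holonomy $\pm\be_b$ for some $b$, and so has weight $0$. On $F$, every holonomy is $\pm I$. The region between the boundary loops of a bounded dual cluster contains no marked point, so the holonomies of these loops multiply to $I$. Each loop borders exactly one dual cluster. Therefore the product of $W_\chi(\ell)$ over all loops equals $\mathbf 1_F$ when $\bc=1$. When $\bc=0$, the unbounded dual cluster contributes the deterministic sign $W_\chi(\partial D)$. In both cases
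\[
\E^\bc_{D_\delta}\Big[\prod_j\spin^{a_j}_{z_j}\Big]=\Big|\sum_\Gamma\phi^\bc_{D_\delta}[E_\delta(\Gamma)]\,W_\Gamma(\be_a)\Big|.
\]
Now~\eqref{e.gen} and~\eqref{e.D} give~\eqref{e.domain}, whose right side does not depend on the choice of $s$.

\emph{Step 3: the plane.} Let $\mathsf P$ be a partition without singletons. For large $L$,
\begin{equation}\label{e.mix}
\limsup_{\delta\to0}f(\delta)^{-n}\big|\phi_{\delta\Z^2}[E_\delta(\mathsf P)]-\phi^1_{(B_L)_\delta}[E_\delta(\mathsf P)]\big|\le CL^{-c}.
\end{equation}
Indeed, $E_\delta(\mathsf P)$ requires a macroscopic arm at each point, so its probability is $O(f^n)$. The part on which a marked cluster leaves $B_{\sqrt L}$ requires one more arm, and has probability $O(L^{-c}f^n)$. The rest is determined inside $B_{2\sqrt L}$, where the two measures differ by a factor $1+O(L^{-c})$ by mixing.

For unbalanced $a$, some cluster is unbalanced and the full-plane correlation is zero. For balanced $a$, both correlations are sums over partitions into balanced blocks. By~\eqref{e.mix}, it suffices to let $L\to\infty$ in~\eqref{e.domain} with $D=B_L$ and $\bc=1$. Take
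\[
\varphi(z)=\frac{iL}2\,\frac{L-iz}{L+iz}=\frac{iL}2+z+O(L^{-1}).
\]
Apply Lemma~\ref{l.cluster} to the two groups $\varphi(z)$ and $\overline{\varphi(z)}$, with complex conjugate choices of $\lambda$. It gives $Q(x,(\xi s,\xi\bar s))=Q(z,\xi s')^2+o(1)$ for a root vector $s'$ of $z$. Summing fourth roots over $\xi$ proves~\eqref{e.plane}.
\end{proof}

\section{Remainder of the proof of Proposition~\ref{p.main}}\label{s.rest}

\subsection{Derivation of (A): tails of the lamination}\label{s.A}
Choose $d>0$ such that $B_{4d}(z_j)\subset D$ and the rays are more than $8d$ apart. Suppose that $R_j\le r_j$. Consider the primal or dual cluster just outside $\ell_j$, or the cluster of $z_j$ if $\ell_j$ does not exist. It comes within $r_j+\delta$ of $z_j$. It also leaves $B_d(z_j)$, since otherwise its outer boundary would surround $z_j$ alone. By RSW, such an arm has probability at most $C\alpha_\delta(r_j)$ under any boundary condition on $B_{2d}(z_j)$. It therefore suffices to prove
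\begin{equation}\label{e.tail}
\phi^\bc_{D_\delta}\big[|\boldsymbol\Gamma|\ge k\,\big|\,\mathcal F\big]\le Ce^{-ck^2},
\end{equation}
where $\mathcal F$ is generated by the edges in the discs $B_{2d}(z_j)$.

Cutting the plane along the rays leaves a topological disc, in which the loops of $\boldsymbol\Gamma$ become disjoint arcs. If some arc joins a ray to itself, an innermost such arc either closes up around $z_j$ alone or bounds a bigon with the ray. The first case is excluded, and a bigon can be removed by an isotopy that deletes two crossings. Hence
\begin{equation}\label{e.min}
\text{once all bigons are removed, every arc joins two different rays.}
\end{equation}
On $\{|\boldsymbol\Gamma|\ge k\}$, the loops thus contain $k$ disjoint paths between different rays. Each has a subpath of diameter at least $d$ that stays $3d$ away from all rays.

Let $C\le N\le c/\delta$. Consider the $O(N^2)$ square annuli with radii $1/N$ and $2/N$, centered on $N^{-1}\Z^2$, that meet $D_\delta$ and avoid the discs $B_{2d}(z_j)$. Let $K$ be the total number of times they are crossed by loops. The subpaths above give $K\ge ckN$.

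Given the edges outside one annulus, its number of crossings has a uniform exponential tail. To see this for $\bc=1$, explore the dual crossing clusters one at a time. The open edges that bound them, like the wired boundary, only hinder a further dual crossing. By RSW, such a crossing has conditional probability at most $1-c$. For $\bc=0$, exchange primal and dual.

Split the annuli into a bounded number of disjoint families. H\"older's inequality gives $\phi^\bc_{D_\delta}[e^{cK}|\mathcal F]\le e^{CN^2}$, so the left side of~\eqref{e.tail} is at most $e^{CN^2-ckN}$. We may assume that $k$ is large, and that $k\le C/\delta$ since $|\boldsymbol\Gamma|\le C/\delta$. Taking $N$ to be a small multiple of $k$ proves~\eqref{e.tail}.\qed

\subsection{Derivation of (B): from points to small holes}
For a simple lattice circuit $\mathcal C$ around $0$, let $\phi^1_{\mathcal C}$ be the wired measure inside it. Let $\cA_r$ be the event $\{R_1\le r\}$ for the single marked point $0$. This event is increasing, because $\ell_1$ bounds the hole of the boundary cluster around $0$. The coupling below follows~\cite[Section~3]{GPS} and~\cite{Cam}.

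\begin{lemma}\label{l.ratio}
If $C\delta\le r\le c\eps$, $\eps\le\frac12$, and $\mathcal C$ surrounds $B_\eps$, then
\[
\frac{\phi^1_{\mathcal C}[\cA_0]}{\alpha_\delta(0)}=\big(1+O((r/\eps)^c)\big)\frac{\phi^1_{\mathcal C}[\cA_r]}{\alpha_\delta(r)}.
\]
\end{lemma}

\begin{proof}
Put $\psi(\mathcal C):=\phi^1_{\mathcal C}[\cA_0|\cA_r]$ and $\pi_r:=\phi_{\delta\Z^2}[0\leftrightarrow\partial B_r]$. The event $\cA_0$ occurs if $\cA_r$ does and $0$ is connected to an open circuit in $B_{3r}$ around $B_{2r}$. So $\psi(\mathcal C)\ge c\pi_r$ by FKG and RSW. In the other direction, Koebe's theorem gives $\{\mathcal C\leftrightarrow B_{r/5}\}\subset\cA_r$. Hence, given $\cA_r$ and any edges outside $B_{3r}$, the probability of $\cA_0$ is at most $\phi^1_{B_{r/5}}[0\leftrightarrow\partial B_{r/10}]\le C\pi_r$.

Let $\mathcal C'$ be the circuit bounding $\DD_\delta$. We couple $\omega\sim\phi^1_{\mathcal C}[\,\cdot\,|\cA_r]$, $\omega'\sim\phi^1_{\mathcal C'}[\,\cdot\,|\cA_r]$ and $\omega_0\sim\phi^0_{B_\eps}$ by revealing edges of $B_\eps$ one at a time, using common uniform variables. By FKG and comparison of boundary conditions, $\omega_0\le\omega,\omega'$ on the revealed edges. Explore in this way the dual clusters of $\omega_0$ attached to $\partial B_\eps$, and stop if they reach $B_{4r}$.

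By RSW, with probability $1-O((r/\eps)^c)$ the exploration ends at a circuit $\mathcal C''$ around $B_{3r}$ that is open in all three configurations, with no edge inside it revealed. The event $\cA_r$ forces $\mathcal C''$ to be connected to the boundary. The conditional probability of $\cA_0$ is then $\psi(\mathcal C'')$ for both $\omega$ and $\omega'$. Therefore $|\psi(\mathcal C)-\psi(\mathcal C')|\le C(r/\eps)^c\pi_r$, which is the claim.
\end{proof}

To prove~\eqref{e.B}, we may assume by~\eqref{e.A} that $\eps:=(\max_jr_j)^{1/2}$ is small. Let $H$ be the event that:
\begin{itemize}
\item each $B_d(z_j)$ contains an open circuit around $B_\eps(z_j)$, the outermost being $\mathcal C_j$;
\item $\boldsymbol\Gamma=\Gamma$, and no loop outside these circuits surrounds exactly one marked point.
\end{itemize}
It is determined by the edges on and outside the circuits. For $r'\in\{0,r\}$, the Markov property gives
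\[
\phi^\bc_{D_\delta}[H,\ R_j\le r'_j\text{ for all }j]=\phi^\bc_{D_\delta}\Big[\mathbf 1_H\prod_j\phi^1_{\mathcal C_j}[\cA_{r'_j}]\Big],
\]
with the events centered at $z_j$. Divide by $\prod_j\alpha_\delta(r_j')$. By Lemma~\ref{l.ratio} and~\eqref{e.A}, the results for $r'=0$ and $r'=r$ differ by $O(\eps^c)$.

Suppose now that $\boldsymbol\Gamma=\Gamma$ and $R_j\le r_j'$ for all $j$, but $H$ fails. Since $\Gamma$ is admissible, the $n$ arms found in Section~\ref{s.A} are primal. Since $r_j'<\eps$, the failure of $H$ means that some circuit is missing. So a dual path crosses $B_d(z_j)\setminus B_\eps(z_j)$ for some $j$. By FKG and RSW, all this has probability at most $C\eps^c\prod_j\alpha_\delta(r'_j)$. This proves~\eqref{e.B}.\qed

\subsection{Construction and degeneration of the tau function}\label{s.tau}

\begin{lemma}\label{l.Y}
The map $Y$ exists, is unique up to a left factor in $\SU$, and satisfies
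\begin{equation}\label{e.Ybound}
0\le\log\|Y(w)\|\le\sum_j\theta_jG_D(w,z_j).
\end{equation}
\end{lemma}

\begin{proof}
Take $D=\DD$. Holomorphic vector bundles on $\CC$ are trivial~\cite[\S\S30--31]{For}. So there is an $\SL$-valued $Y_0$ on $\CC\setminus z$ with the required monodromy and local form. On $\partial\DD$, the matrix $Y_0Y_0^*$ is single-valued, real-analytic and positive definite. By matrix spectral factorization~\cite{GK}, it equals $FF^*$, where $F^{\pm1}$ are holomorphic in $\DD$ and continuous on $\overline\DD$. Since $|\det F|=1$ on $\partial\DD$, the determinant is constant and can be taken to be $1$. Set $Y=F^{-1}Y_0$.

The function $\log\|Y\|-\sum_j\theta_jG_D(\cdot,z_j)$ is subharmonic off $z$, bounded, and zero on the boundary. This gives~\eqref{e.Ybound}. For two solutions, $\tilde YY^{-1}$ is holomorphic in $\DD$ and has norm at most $1$. It is thus $\SU$-valued, and hence constant.
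\end{proof}

By~\eqref{e.Ybound}, Montel's theorem and uniqueness, $Y$ depends continuously on $(z,\chi)$. In $\HH$, normalize a branch by $Y(\infty)=I$. By Liouville's theorem, $Y$ is then the only map on the sphere with its monodromy and local forms. It therefore agrees with the Schlesinger deformation as $z$ moves. By~\cite{JMU} (see also~\cite[Section~2.2]{Dub}), the form in~\eqref{e.JMU} is closed and
\begin{equation}\label{e.Schl}
\partial_{x_k}Y(w)=-\frac{A_k}{w-x_k}\,Y(w).
\end{equation}

We will use the following inequality. If $K:B_r(w)\to\SL$ is holomorphic, then
\begin{equation}\label{e.Pars}
\sup\log\|K\|\le\eta\quad\Longrightarrow\quad r\|K'(w)\|\le2\sinh\eta.
\end{equation}
Indeed, the squared Hilbert--Schmidt norm of $K$ equals $\|K\|^2+\|K\|^{-2}$, which lies in $[2,2+4\sinh^2\eta]$. Parseval's identity then gives~\eqref{e.Pars}.

Put $\Omega:=\sum_k\res_{x_k}T\,dx_k+\sum_j2\theta_j^2\,d\log(2\Im z_j)$. Let $T_j$ be the function $T$ for the single point $z_j$, for which $Y=((w-z_j)/(w-\bar z_j))^{\Theta_j}$. Then
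\[
\Omega=\sum_j\Omega_j,\qquad \Omega_j:=2\Re\big(\res_{z_j}(T-T_j)\,dz_j\big).
\]
The quadratic differential $(T-T_j)\,dw^2$ has at most a simple pole at $z_j$, so $\Omega_j$ is conformally invariant. Let $d_{\min}$ be the smallest hyperbolic distance between marked points.

\begin{lemma}\label{l.tau}
There is a unique function $h_D(z,\chi)$ with $dh_D=\Omega$ that tends to $0$ as $d_{\min}\to\infty$. It is continuous and conformally invariant, so that
\[
\tau_D=e^{h_D}\prod_j\CR(z_j,D)^{-2\theta_j^2}
\]
is well defined. Moreover:

\emph{(a)} If $d_{\min}\ge c_0$, then $|h_D|\le Ce^{-cd_{\min}}$, with constants depending only on $n$ and $c_0$.

\emph{(b)} Let $D_t$ be decreasing simply connected domains, with all $z_j$ in the interior of $\bigcap_tD_t$. Then $\tau_{D_t}\to\prod_U\tau_U$. Here $U$ runs over the components of this interior that contain marked points, each with the restriction of $(z,\chi)$.
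\end{lemma}

\begin{proof}
For $n=1$ we have $h_D=0$, so let $n\ge2$. Distances and norms of forms are hyperbolic.

\emph{Locality.} Let $(z,\chi)$ and $(\tilde z,\tilde\chi)$ have at most $n$ points each, separated by at least $c_0$. Suppose that they agree in the ball of radius $\lambda\ge c_0/2$ around $z_j$. We claim that
\begin{equation}\label{e.local}
|\Omega_j-\tilde\Omega_j|\le Ce^{-\lambda}.
\end{equation}
Take $D=\DD$ and $z_j=0$, so that the ball is $B_r$ with $r=\tanh(\lambda/2)$. There $K=Y\tilde Y^{-1}$ is single-valued and holomorphic. The function $\log\|K\|$ is nonnegative and subharmonic. By~\eqref{e.Ybound}, its mean over $\partial B_r$ is at most $n\log(1/r)\le Ce^{-\lambda}$. So it is $O(e^{-\lambda})$ on $B_{r/2}$, and $\|K'(0)\|\le Ce^{-\lambda}$ by~\eqref{e.Pars}. From $A=K'K^{-1}+K\tilde AK^{-1}$ we get
\[
\res_0(T-\tilde T)=\tr\big(K(0)^{-1}K'(0)\,\tilde H_j(0)\Theta_j\tilde H_j(0)^{-1}\big).
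\]
The matrix $\tilde H_j(0)$ is bounded, by~\eqref{e.Ybound} on a small circle and the maximum principle. This proves~\eqref{e.local}. Taking $\tilde z=(z_j)$ shows that $|\Omega_j|\le Ce^{-d_j}$, where $d_j$ is the distance from $z_j$ to the other points.

\emph{Construction.} Use geodesic polar coordinates $(r_j,\vartheta_j)$ around a base point. Let $\Delta_t$ multiply all radii by $t\ge1$. By convexity of the hyperbolic distance, $\Delta_t$ expands distances by a factor at least $t$. Hence
\[
h_D(z,\chi):=-\int_{\{\Delta_tz\,:\,t\ge1\}}\Omega
\]
converges locally uniformly, is continuous, and satisfies $h_D\circ\Delta_t\to0$.

Call $z$ generic if the radii are positive and the angles are distinct. Locally uniformly in such angles, the distance between $z_i$ and $z_j$ is at least $r_i+r_j-C$. Since $|\partial_{\vartheta_j}|=\sinh r_j$,
\begin{equation}\label{e.polar}
|\Omega(\partial_{r_j})|\le Ce^{-r_j},\qquad|\Omega(\partial_{\vartheta_j})|\le Ce^{-\min_ir_i}
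\end{equation}
when all radii are large. Thus $\Delta_t^*\Omega\to0$ on the generic set, and Stokes' theorem gives $dh_D=\Omega$ there. The generic set is dense and locally has finitely many components. So the difference between $h_D$ and a local primitive of $\Omega$ is continuous and takes finitely many values. It is therefore constant, and $dh_D=\Omega$ everywhere.

\emph{Proof of (a).} We may assume that $z$ is generic and $r_1\le\dots\le r_n$. By~\eqref{e.polar}, $h_D$ has a limit as $\min_jr_j\to\infty$ at fixed angles. This limit is $0$, since $h_D\circ\Delta_t\to0$. Move $r_j$ to $r_j+jt$. At time $t$ the mutual distances are at least
\[
\max(t,\,d_{\min}-2nt)\ge\frac{d_{\min}+t}{2n+2}.
\]
Integrating $\Omega$ over $t\ge0$ gives (a). Two primitives that vanish as $d_{\min}\to\infty$ coincide, and this uniqueness gives conformal invariance.

\emph{Proof of (b).} Group the points according to $U$. By Carath\'eodory's kernel theorem, the conformal radii and the hyperbolic configuration of each group converge to those in $U$. The distances between groups tend to infinity. It remains to show that
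\[
h_{D_t}(z)-\sum_Uh_{D_t}(z\cap U)\longrightarrow0,
\]
where each group carries the restriction of $\chi$ to a hyperbolic ball around it. Dilate each group around one of its points by a factor that grows from $1$ to $S$. For fixed $S$, this changes the difference by $o(1)$, by~\eqref{e.local}. Afterwards the difference is at most $Ce^{-cS}$, by (a). Let $S\to\infty$.
\end{proof}

For a boundary arc $J$ of $D$ from $w_0$ to $w_1$, define $\cN_D(J):=\frac12\tr(Y(w_0)^{-1}Y(w_1))$, with $Y$ continued along $J$. Then $|\cN_D(J)|\le1$. Let $V_J$ be the set of points from which $J$ has harmonic measure greater than $\frac12$.

\begin{lemma}\label{l.arc}
If the harmonic measure of $J$ from each $z_j$ is within $\eta\le\frac14$ of $0$ or $1$, then $|\cN_D(J)-W_\chi(\partial V_J)|\le C\eta$.
\end{lemma}

\begin{proof}
Take $D=\{|\Im w|<\pi/2\}$, with $J$ its upper side. Then $V_J$ is the upper half of the strip, and each $z_j$ is within $\pi\eta$ of the boundary. For $|\Im w|\le\frac12$ we have $G_D(w,z_j)\le C\eta\,e^{-|\Re(w-z_j)|}$. By~\eqref{e.Ybound} and~\eqref{e.Pars}, $\int_\R\|Y'\|\le C\eta$. So continuing $Y$ along $\R$ changes it by $O(\eta)$. Continuing along $J$ instead multiplies the result by the holonomy of $\partial V_J$.
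\end{proof}

\subsection{Derivation of (C): proof of Theorem~\ref{t.CLE}}
Let $Z_D$ be the left side of~\eqref{e.C}, and $\mathcal R:=\prod_jR_j^{-2\theta_j^2}$. In the disc, \eqref{e.A}, Theorem~\ref{t.input} and~\eqref{e.SSW} give $\PP[R_j\le r_j\text{ for all }j]\le C\prod_jr_j^{1/8}$. Hence $\E[\mathcal R]<\infty$, and by conformal invariance this holds in every $D$. The case $n=1$ is~\eqref{e.SSW}. We proceed by induction on $n$.

Nested $\CLE$ is generated by the symmetric branching $\SLE(-2)$; see~\cite{She,SW,WW} and~\cite[Section~4]{ASW}. The branch aimed at $z_1$ is a radial Loewner chain $(D_t)$, parametrized by log-conformal radius. It comes with a boundary arc $J_t$ between the tip and the force point. We use the following properties.
\begin{itemize}
\item The harmonic measure of $J_t$ from $z_1$ is $|X_t|/\pi$, where $X$ is a standard Brownian motion run until its exit time $\sigma$ from $(-\pi,\pi)$.
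\item During an excursion of $X$, the chain is a chordal $\SLE$ from the tip to the force point. It traces a loop of the ensemble, whose inner side is $J_t$. The loop completed at time $\sigma$ is the outermost one around $z_1$.
\item Branches aimed at different points agree, up to time change, until the points are separated. They are conditionally independent afterwards.
\end{itemize}
Let $\zeta$ be the minimum of $\sigma$ and the first time at which the marked points are separated. Let $\ell$ be the loop completed at time $\zeta$, and set $W_\chi(\ell)=1$ if there is none. Given the past, the remaining components $U$ that contain marked points carry independent nested ensembles. Hence
\begin{equation}\label{e.recZ}
Z_D=\E\Big[W_\chi(\ell)\prod_UZ_U\Big].
\end{equation}
This includes the case $\ell=\ell_j$, where $\cos(2\pi\theta_j)R_j^{-2\theta_j^2}=W_\chi(\ell)Z_{\itr\ell}$ by the case $n=1$. We show that $\tau$ satisfies the same relation, using
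\[
M_t:=\tau_{D_t}\,\cN_{D_t}(J_t).
\]

\emph{Step 1: during excursions.} Map the current domain to $\HH$ with the force point at $\infty$, and normalize $Y(\infty)=I$. In chordal time, the driving function $w_t$ is a Brownian motion of variance $4t$, and $dx_k=2\,dt/(x_k-w_t)$. With $\theta_{n+j}=\theta_j$, the definition of $\tau$ gives
\[
\frac{d}{dt}\log\tau_{D_t}=\sum_k\Big(\frac{2\res_{x_k}T}{x_k-w_t}-\frac{2\theta_k^2}{(x_k-w_t)^2}\Big)=-2T(w_t).
\]
By It\^o's formula and~\eqref{e.Schl}, the drift of $Y(w_t)$ is
\[
2(A'+A^2)Y+2\sum_k\frac{A_k}{(w_t-x_k)^2}\,Y=2A^2Y=2T(w_t)Y.
\]
The last equality holds because $A$ is a traceless $2\times2$ matrix. The two drifts cancel, so $M$ is a local martingale during each excursion.

\emph{Step 2: across the zeros of $X$.} Let $\zeta_N$ be the minimum of $\sigma$ and the first time at which some $z_j$ is at hyperbolic distance $N$ from $z_1$ in $D_t$. Hyperbolic distances increase with $t$. So, up to time $\zeta_N$, the configuration stays in a compact set modulo conformal maps, and the conformal radii are bounded below by Koebe's theorem. It follows that $\tau_{D_t}$ is bounded and Lipschitz in radial time. Moreover $|1-\cN_{D_t}(J_t)|\le CX_t^2$, because $1-\frac12\tr g=O(\|g-I\|^2)$ on $\SU$.

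Split $[0,\zeta_N]$ at the successive times at which $|X|$ reaches $\eps$ and then returns to $0$. By Step~1, the increments of $M$ on the intervals from $\eps$ to $0$ have mean zero. The other intervals have expected number $O(1/\eps)$ and expected total length $O(\eps)$. On each of them, the increment is at most $C(\eps^2+\text{length})$. Letting $\eps\to0$ gives $\E[M_{\zeta_N}]=\tau_D$.

\emph{Step 3: the limit $N\to\infty$.} As $t\uparrow\zeta$, the harmonic measure of $J_t$ from $z_j$ converges, by the first property applied to the branch aimed at $z_j$. If $\zeta$ ends an excursion, the limit is $1$ inside $\ell$ and $0$ outside. In that case $V_{J_t}$ eventually contains any given compact subset of $\itr\ell$, and no marked point outside $\ell$. So $\partial V_{J_t}$ is homotopic to $\ell$. Otherwise, zeros of $X$ accumulate at $\zeta$ from the left, because a chordal $\SLE$ separates nothing before it ends. Then all the limits are $0$.

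In both cases Lemmas~\ref{l.tau}(b) and~\ref{l.arc} give $M_{\zeta_N}\to W_\chi(\ell)\prod_U\tau_U$. For $t<\zeta$ we have $\itr\ell_j\subset D_t\subset D$, so $|M_t|\le\tau_{D_t}\le C\mathcal R$ by Lemma~\ref{l.tau}(a). By dominated convergence,
\begin{equation}\label{e.rectau}
\tau_D=\E\Big[W_\chi(\ell)\prod_U\tau_U\Big].
\end{equation}

\emph{Step 4: conclusion.} By the induction hypothesis, the integrands in~\eqref{e.recZ} and~\eqref{e.rectau} agree unless $\ell$ surrounds all $n$ points. Let $U_k$ be the interior of the $k$th loop around $z_1$, and $F_k$ the event that $U_k$ contains all the points. Iterating,
\[
|Z_D-\tau_D|\le\E\big[\mathbf 1_{F_k}|Z_{U_k}-\tau_{U_k}|\big]\le C\,\E[\mathbf 1_{F_k}\mathcal R].
\]
Only finitely many loops surround two given points, so the right side tends to $0$.\qed

\subsection{Derivation of (D): quaternion monodromy}
We first record how $Q$ factorizes. Laplace expansion along the three blocks of columns gives
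\begin{equation}\label{e.Laplace}
\det\sM_s=\sum_{(b_j)}(-1)^{\#\{i<j:\,b_i>b_j\}}\prod_{j:\,b_j=a_j+1}s_j\prod_{j:\,b_j=a_j-1}(-1)\prod_{i<j:\,b_i=b_j}(x_j-x_i).
\end{equation}
The sum is over sequences with $b_j\ne a_j$ that take each value $b$ exactly $k_b$ times. Let $c_j$ be the label other than $a_j$ and $b_j$. Define the charge $q_j:=\frac12(\be_{b_j}-\be_{c_j})$, viewing the $\be_b$ as an orthonormal basis of $\R^3$. The condition on $(b_j)$ then reads $\sum_jq_j=0$.

By~\eqref{e.s}, $\prod_js_j^2=\pm1$. So the product of the $s_j$ in a term of~\eqref{e.Laplace} has modulus $\prod_j|P_{b_j}(x_j)/P_{c_j}(x_j)|^{1/4}$. Collecting exponents shows that the term, multiplied by $\prod_{i<j}|x_i-x_j|^{-\beta_{ij}}$, has modulus
\begin{equation}\label{e.Coulomb}
\prod_{i<j}|x_i-x_j|^{q_i\cdot q_j}.
\end{equation}

\begin{lemma}\label{l.cluster}
Suppose that $x$ splits into groups $x^\iota=Lw_\iota+\hat x^\iota+o(1)$ as $L\to\infty$, where the $w_\iota\in\CC$ are distinct and each group has balanced labels. Let $m^\iota_b$ count the labels $b$ in group $\iota$, and let $\lambda^\iota_b$ be a square root of $\prod_{\kappa\ne\iota}(Lw_\iota-Lw_\kappa)^{m_b^\kappa}$. Then every root vector $s$ of $x$ has the form
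\[
s_j=(s^\iota_j+o(1))\,\lambda^\iota_{a_j+1}/\lambda^\iota_{a_j-1}\qquad\text{for $j$ in group $\iota$},
\]
with $s^\iota$ a root vector of $\hat x^\iota$, and $Q(x,s)=\prod_\iota Q(\hat x^\iota,s^\iota)+o(1)$.
\end{lemma}

\begin{proof}
The form of $s$ follows from~\eqref{e.s}. If group $\iota$ has total charge $q^\iota$, then~\eqref{e.Coulomb} is of order $L^{-\sum_\iota|q^\iota|^2/2}$. So only the terms with all $q^\iota=0$ survive. Such a term corresponds to a choice of one term of~\eqref{e.Laplace} for each group, and~\eqref{e.Coulomb} factorizes in the limit.

For the phases, number the points group by group. The factors $\prod_j\lambda^\iota_{b_j}/\lambda^\iota_{a_j-1}$, the inversions between groups, and the leading part of the Vandermonde factors between groups depend only on how often each $b$ occurs in each group. These counts are the same for all surviving terms. The phases therefore factorize, up to one common factor.
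\end{proof}

We now prove~\eqref{e.D}. We may take $D=\HH$ and $x=(z,\bar z)$. In the adjoint representation the monodromy is diagonal, and the computation is an instance of the principle that Schlesinger transformations multiply tau functions by determinants~\cite{JM}.

\emph{Step 1: a polynomial matrix.} Let $\Psi\in\mathrm{SO}_3(\CC)$ be the matrix of $X\mapsto YXY^{-1}$ in the basis $\be_1,\be_2,\be_3$. Its $b$th column changes sign around $x_j$ exactly when $a_j\ne b$. Fix branches $y_b:=\sqrt{P_{b-1}P_{b+1}}$. Then $\sG:=\Psi\diag(y_1,y_2,y_3)$ is single-valued.

The local exponents of $\Psi$ at $x_j$ are $0$ on $\be_{a_j}$, and $\frac12,-\frac12$ on the two vectors $\be_{a_j+1}\pm i\be_{a_j-1}$, in some order. So $\sG$ is bounded near $x_j$. It is therefore polynomial, its $b$th column has degree at most $k_b$, and $\det\sG=\pm\prod_j(w-x_j)$. The vector with exponent $\frac12$ shows that the kernel of $\sG(x_j)$ is spanned by
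\[
v_j=s_j\be_{a_j+1}-\be_{a_j-1},\qquad s_j=\pm i\,(y_{a_j-1}/y_{a_j+1})(x_j).
\]
Thus $s$ is a root vector, and $\sM_s$ maps a row vector $p$ of polynomials to $(p(x_j)v_j)_j$. Since $\sG$ is real on $\R$, we have $s_{n+j}=\bar s_j$. Changing $\xi_j$ reverses $\Theta_j$ and no other $\Theta_i$, so it changes the signs of $s_j$ and $s_{n+j}$ only. It remains to show that $\tau_\HH^4=Q(x,s)$.

\emph{Step 2: logarithmic derivatives.} Put $\sB:=\sG^{-1}\sG'$ and $\Lambda:=\diag(y_b'/y_b)$. The matrix $\Psi^{-1}\Psi'$ is antisymmetric, and is conjugate to $\sB-\Lambda$ by a diagonal matrix. Hence the diagonal of $\sB$ is $\Lambda$. Since $\tr(\operatorname{ad}A)^2=4\tr A^2$, we get
\begin{equation}\label{e.4T}
4T=\tfrac12\tr(\sB-\Lambda)^2=\tfrac12\tr\sB^2-\tfrac12\tr\Lambda^2.
\end{equation}
The residue of $\sG^{-1}$ at $x_j$ is $v_jt_j$, for a row vector $t_j$ with $t_j\sG(x_j)=0$. So the residue of $\sB$ is $v_jt_j\sG'(x_j)$. Its diagonal is the residue of $\Lambda$, which gives
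\[
t_j\sG'(x_j)v_j=1,\qquad s_j\,t_j\sG'(x_j)\be_{a_j+1}=\tfrac12.
\]
The row vector $p^{(j)}(w):=t_j\sG(w)/(w-x_j)$ is polynomial, with entries of degree less than $k_b$. It satisfies $p^{(j)}(x_i)v_i=\mathbf 1_{i=j}$. These vectors therefore give the inverse of $\sM_s$, and
\[
d\log\det\sM_s=\sum_j\Big((p^{(j)})'(x_j)v_j\,dx_j+p^{(j)}(x_j)\,dv_j\Big)
=\sum_j\Big(\tfrac12t_j\sG''(x_j)v_j\,dx_j+\tfrac12\,d\log s_j\Big).
\]
The terms $d\log s_j$ sum to zero, since $\prod_js_j^2=\pm1$. From $\tr\sB^2=\tr(\sG^{-1}\sG'')-(\tr\sB)'$ we get $t_j\sG''(x_j)v_j=\res_{x_j}\tr\sB^2$. Finally, $y_b'/y_b=\frac12\sum_{a_j\ne b}(w-x_j)^{-1}$, so
\[
\sum_j\res_{x_j}\big(\tfrac12\tr\Lambda^2\big)\,dx_j=\sum_{i<j}\beta_{ij}\,d\log(x_i-x_j).
\]
Inserting these identities in~\eqref{e.4T} and taking real parts gives $4\,d\log\tau_\HH=d\log Q$.

\emph{Step 3: the constant.} Move the points to $z_j=jL+i$ and let $L\to\infty$. By Lemma~\ref{l.tau}(a), $\tau_\HH^4\to2^{-n/2}$. Apply Lemma~\ref{l.cluster} to the pairs $(z_j,\bar z_j)$. The numbers $\lambda^\iota_b$ are real, so each pair has root vector $\pm(i,-i)$ and contributes $2^{-1/2}$. Thus $Q\to2^{-n/2}$ as well, and $\tau_\HH^4=Q$.\qed

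\subsection{Derivation of (E): the lamination basis}
Let $[\cdot,\cdot]$ be the determinant form on $\CC^2$. Use it to identify traceless matrices with symmetric tensors in $\CC^2\otimes\CC^2$. Consider disjoint simple loops that cross the $j$th ray $l_j$ times, and put $l=\sum_jl_j$. In the cut plane they form a non-crossing matching of $2l$ boundary points, and every such matching arises in this way. Place the two slots of one copy of $u_j$ on the two sides of each crossing. Since $u_j^{-1}=-u_j$, the product of the traces is, up to sign, the contraction of $\bigotimes_ju_j^{\otimes l_j}$ along the matching.

\emph{Independence.} A linear relation among the $W_\Gamma$ on $\mathbb S^n$ extends to complex traceless matrices $u_j$ of determinant one. Given $v_j\in\CC^2\setminus\{0\}$, there are such matrices with $u_j=t\,v_j\otimes v_j+O(1)$ as $t\to\infty$. Then $t^{-|\Gamma|}W_\Gamma$ tends to a non-zero multiple of $\prod[v_i,v_j]$, with one factor for each arc of a minimal representative. By~\eqref{e.min}, these arcs form a loopless non-crossing multigraph on the $n$ rays, and this multigraph determines $\Gamma$. The bracket monomials of distinct such multigraphs are linearly independent; this is the classical non-crossing basis of $\mathrm{SL}_2$-invariants~\cite[Section~2]{HMSV}. So the coefficients of highest degree in the relation vanish, and the relation is trivial.

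\emph{The bound.} Let $W=\sum_{|\Gamma|\le k}c_\Gamma W_\Gamma$. Expanding in spherical harmonics writes $W$ as a combination of monomials of degree $l\le k$ in the entries of the $u_j$. The absolute values of the coefficients sum to at most $C^k\|W\|_{L^2}$.

Since $W$ is invariant under simultaneous conjugation, we may average each monomial over $\SU$. Wick's formula on the unit sphere of $\CC^2$ gives
\[
\int_{\SU}\prod_{i=1}^l(gv_i)_1(gv_i')_2\,dg=\frac1{(l+1)!}\sum_{\pi\in S_l}\prod_{i=1}^l[v_i,v'_{\pi(i)}].
\]
Products with unequal numbers of first and second coordinates average to zero. So an averaged monomial is a combination of contractions along matchings, with coefficients of total size at most $1$.

Number the $2l$ slots along the boundary, and write each bracket with increasing indices. The Pl\"ucker relation
\[
[v_1,v_3][v_2,v_4]=[v_1,v_2][v_3,v_4]+[v_1,v_4][v_2,v_3]
\]
turns any matching into a nonnegative combination of non-crossing ones. At $v_j=(1,j)$ every bracket lies in $[1,2l]$, so the coefficients sum to at most $(2l)^l$. Finally, a non-crossing matching gives either $0$ or $\pm2^NW_\Gamma$, with $N\le l$ and $|\Gamma|\le l$. By independence, the coefficients obtained in this way are the $c_\Gamma$. This proves~\eqref{e.E}.\qed

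\section{Proof of Corollary~\ref{c.field}}

Each $\Phi^b_\delta$ has the law of the field studied in~\cite{CX}. By~\cite[Section~5]{CX} it is tight, and for each test function its limiting $2k$-th moment is at most $C^{2k}(2k)!$. By Minkowski's inequality, a sum of three tested fields obeys a bound of the same form, and so satisfies Carleman's condition. It therefore suffices to prove that the mixed moments converge.

Let $d_j$ be the distance from $z_j$ to the nearest other point, truncated to $[\delta,1]$. The correlation is the probability of an event that requires an arm from each $z_j$ to distance $d_j/4$, whenever $d_j\ge C\delta$. The corresponding discs $B_{d_j/2}(z_j)$ are disjoint. By quasi-multiplicativity and the one-arm exponent~\cite{q4},
\[
0\le\varrho(\delta)^{-n/2}\,\E_\delta\Big[\prod_j\spin^{a_j}_{z_j}\Big]\le C\prod_jd_j^{-1/4}.
\]
The nearest-neighbor graph is a forest, in which each edge is used at most twice. So the right side is bounded in $L^2_{\rm loc}(\CC^n)$, uniformly in $\delta$. The left side is thus locally uniformly integrable, and Theorem~\ref{t.Potts}(i) gives the convergence of the moments.\qed

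\end{document}
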